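\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}

\begin{document}

\title[Locally repeated values at several shifts]{On locally repeated values of arithmetic functions at several shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Erd\H{o}s, Pomerance and S\'ark\"ozy predicted how often two consecutive integers have the same number of divisors, or of distinct prime divisors. Rudnick extended their conjecture to $r$ shifts, and proved an analogue for polynomials over a large finite field. We show that over the integers the conjectured exponent is correct for every $r$: for any distinct $a_1,\dots,a_r$, the number of $n\le x$ with $d(n+a_1)=\dots=d(n+a_r)$ is $x/(\log\log x)^{(r-1)/2+o(1)}$. The same holds for $\omega$ and for the higher divisor functions. The result is unconditional and holds for all large $x$.
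\end{abstract}

\maketitle

\section{Introduction}

How often does an arithmetic function take the same value at several neighbouring integers? For the divisor function and two neighbours, the question goes back to Erd\H{o}s and Mirsky and is now quite well understood. For three or more neighbours there is a precise conjecture, which Rudnick \cite{Rudnick} formulated and proved in the model of $\mathbb F_q[T]$ with $q\to\infty$. In this paper we return to the integers and prove that the conjectured power of $\log\log x$ is the right one, for any number of shifts.

\subsection{The problem of Erd\H{o}s and Mirsky}
For an arithmetic function $\alpha$ and distinct integers $a_1,\dots,a_r$, set
$$
S_\alpha(\vec a;x):=\#\Big\{n\le x:\ \alpha(n+a_1)=\dots=\alpha(n+a_r)\Big\},
$$
where we count only those $n$ for which all $n+a_i$ are positive. We write $d_k(n)$ for the number of ordered factorizations of $n$ into $k$ factors, and $d=d_2$. As usual, $\omega(n)$ and $\Omega(n)$ count the prime divisors of $n$ without and with multiplicity.

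Erd\H{o}s and Mirsky \cite{EM} asked whether $d(n)=d(n+1)$ infinitely often, and Heath-Brown \cite{HB}, building on an idea of Spiro, showed that this is so. Erd\H{o}s, Pomerance and S\'ark\"ozy \cite{EPS2,EPS3} conjectured that $S_\alpha(0,1;x)$ has order $x/\sqrt{\log\log x}$ for $\alpha=d,\omega,\Omega$, and proved the upper bound. Hildebrand \cite{Hildebrand} obtained $S_d(0,1;x)\gg x/(\log\log x)^3$. Recently Tao and Ter\"av\"ainen \cite{TT} proved an asymptotic formula for $S_\alpha(0,1;x)$, for all $x$ outside a set of logarithmic density zero. Their proof rests on quantitative bounds for two-point correlations of multiplicative functions; see also \cite{HR,Pilatte,OpenAI}.

For $r$ shifts, the conjecture in \cite{Rudnick} is
\begin{equation}\label{eq:conj}
S_\alpha(\vec a;x)\sim \frac{1}{\sqrt r\,(2\pi)^{(r-1)/2}}\cdot\frac{x}{(\log\log x)^{(r-1)/2}}\;.
\end{equation}
For $\alpha=d$ the constant needs an arithmetic correction, already when $r=2$; see \cite{TT}. Upper bounds of the expected size follow from sieve methods, as in \cite{NT,Tenenbaum}. The difficulty lies in the lower bound, and for three or more consecutive integers we know of none in the literature that tends to infinity.

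\subsection{Coincidences of any number of shifts}
Throughout the paper $x$ is large, and
$$
L:=\log\log x,\qquad z:=\exp\sqrt{\log L\cdot\log\log L}\;.
$$
Note that $z=L^{o(1)}$. Our main result is

\begin{theorem}\label{thm:main}
Let $\alpha=\omega$, or $\alpha=d_k$ with $k\ge2$. For any $r\ge2$ and any distinct integers $a_1,\dots,a_r$ there is a constant $B$ so that for all large $x$,
$$
\frac{x}{L^{(r-1)/2}}\,z^{-B}\ \le\ S_\alpha(\vec a;x)\ \ll\ \frac{x}{L^{(r-1)/2}}\;.
$$
In particular
$$
S_\alpha(\vec a;x)=\frac{x}{(\log\log x)^{(r-1)/2+o(1)}},\qquad x\to\infty\;.
$$
\end{theorem}

Thus runs of $r$ consecutive integers with the same number of divisors (see \cite{EM,Spataru}) occur for every $r$, and with the frequency predicted by \eqref{eq:conj} up to a factor $(\log\log x)^{o(1)}$. We do not obtain the asymptotic formula or the exact order of magnitude, and our lower bound does not apply to $\Omega$. The reasons are explained in \S\ref{sec:discussion}.

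The values at the different shifts can also be prescribed separately. To treat all cases together, let $g$ denote one of the multiplicative functions $2^{\omega}$ or $d_k$. In the first case put $k=2$, so that always $g(p)=k$ for primes $p$.

\begin{theorem}\label{thm:local}
For distinct integers $a_1,\dots,a_r$, $r\ge 2$, there are a constant $B$ and a positive integer $\beta$ with the following property. Fix $A>0$. For all large $x$, and all integers $\ell_1,\dots,\ell_r$ with $|\ell_i-L|\le A\sqrt L$,
$$
\frac{x}{L^{r/2}}\,z^{-B}\le\#\Big\{n\le x:\ g(n+a_i)=\beta k^{\ell_i},\ 1\le i\le r\Big\}\ll\frac{x}{L^{r/2}}\;.
$$
For $g=2^\omega$ one may take $\beta=1$, so that the conditions read $\omega(n+a_i)=\ell_i$.
\end{theorem}

\subsection{The method}
We prove the lower bounds in two steps.

In the first step (\S\ref{sec:system} and \S\ref{sec:sieve}) we construct a system of $N$ shifts $n+h_v$, with $N$ much larger than $r$. If these $N$ integers all have nearly the prescribed number of prime factors, then some $r$ of them give a solution after division by a common factor. This follows the plan of Heath-Brown \cite{HB} and Hildebrand \cite{Hildebrand}, with a different system of shifts. Ours is a small set containing dilates of $\vec a$ by many distinct factors, put in place by the Chinese Remainder Theorem. Such sets appear in the work of Ruzsa \cite{Ruzsa}, and of Green and Ruzsa \cite{GR}, on a problem of Erd\H{o}s and Selfridge and the arithmetic Kakeya conjecture.

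As in Hildebrand's argument, each of the $N$ shifts costs a factor $L^{-1/2}$, so this step alone gives an exponent that is far too large. The second step, which is the main point of the paper, recovers the cost of the $N-r$ shifts that are not part of the solution. Put
$$
y_1:=e^{z^3},\qquad y_2:=x^{1/y_1}.
$$
Let $\cR$ be the set of primes in $(y_1,y_2]$, let $\omega^*(m)$ be the number of primes of $\cR$ dividing $m$, and set
\begin{equation}\label{eq:Lambda}
\Lambda:=\sum_{p\in\cR}\frac1p=L-z^3-3\log z+o(1),\qquad \pi_\kappa:=e^{-\Lambda}\frac{\Lambda^\kappa}{\kappa!}\;.
\end{equation}
Let $\cP$ be the set of primes in $(z/2,z]$, and let $P$ be their product. We say that an integer has \emph{type $K$} if it is divisible by exactly $K$ primes of $\cP$, and by the square of none of them. A function $f$ on $\N$ is \emph{$\cP$-invariant} if $f(pm)=f(m)$ for all $p\in\cP$ and $m\in\N$.

\begin{theorem}\label{thm:indep}
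Fix $s\ge1$, $W\ge1$ and distinct integers $h_0,\dots,h_s$. Let $K\ge1$, and let $\cN$ be a union of residue classes modulo $WP^2$ such that $n+h_0,\dots,n+h_s$ have type $K$ for every $n\in\cN$. Then for all $\cP$-invariant functions $f_1,\dots,f_s:\N\to\{0,1\}$ and all integers $\kappa\ge0$,
$$
\sum_{\substack{x/2<n\le x\\ n\in\cN}}\Big(\one_{\omega^*(n+h_0)=\kappa}-\pi_\kappa\Big)\prod_{i=1}^s f_i(n+h_i)
\ll x\big(2z^{-1/s}\big)^{K/2}+xe^{-z}.
$$
The implied constant depends only on $W$ and $h_0,\dots,h_s$.
\end{theorem}

The functions $f_i$ may depend on the large prime factors in any way. By taking $K$ to be a large multiple of $\log L/\log z$ we save any fixed power of $\log\log x$, for correlations of any order and at every scale.

The proof, in \S\ref{sec:indep}, starts by dilating the correlation, as in Tao's work on the Chowla conjecture \cite{Tao}. Composite dilations were used for two-point correlations in \cite{Pilatte,OpenAI}. We dilate by a set that is nearly closed under multiplication by the primes of $\cP$. The resulting sum involves so few values of the $f_i$ that a union bound over all of them succeeds, and no spectral estimate is needed.

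\section{A system of shifts}\label{sec:system}

Everything in this section depends only on $g$ and $\vec a$, and not on $x$.

\subsection{Labelling a grid}
Let $E=\{1,\dots,T\}^r$, and let $V$ be the set of axis-parallel lines in this grid. We write $v_i(e)$ for the line through the point $e\in E$ in direction $i$. Set
\begin{equation}\label{eq:NC}
N:=|V|=rT^{r-1},\qquad C:=\big\lceil 4r\big(4\log(9N+10)+5\big)\big\rceil .
\end{equation}
Call a function $\chi:V\to\Z_{\ge0}$ \emph{small} if at least half of the points $e\in E$ satisfy $\chi(v_i(e))\le C$ for all $i$.

\begin{lemma}\label{lem:labels}
If $T$ is large in terms of $r$, there are labels $\lambda_i(e)\in\{0,\dots,C\}$, for $e\in E$ and $1\le i\le r$, with the following property. For every small $\chi$ there is a point $e\in E$ with $\chi(v_i(e))=\lambda_i(e)$ for all $i$.
\end{lemma}

\begin{proof}
Choose the labels independently and uniformly at random. For a given small $\chi$, the probability that no point works is at most $\exp(-\frac12T^r(C+1)^{-r})$. Replacing $\chi$ by $\min(\chi,C+1)$, we need to consider only $(C+2)^N$ functions. Since $C\ll_r\log T$, for large $T$ we have
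$$
rT^{r-1}\log(C+2)<\tfrac12T^r(C+1)^{-r}.
$$
Hence some choice of labels works for all small $\chi$.
\end{proof}

We fix such a $T\ge2$ and such labels.

\subsection{Realizing the labels by congruences}
The value $g(p^j)$ does not depend on the prime $p$. Put
$$
\rho_j:=k\,\frac{g(p^j)}{g(p^{j+1})},\qquad j\ge0,
$$
so that $\rho_0=1$. There are integers $j_1,j_2,j_3,j_4\ge0$ with
\begin{equation}\label{eq:rho}
\rho_{j_1}\rho_{j_2}=k\theta,\qquad\text{where }\ \theta:=\rho_{j_3}\rho_{j_4}\;.
\end{equation}
Indeed, for $g=2^\omega$ we have $\rho_1=2$, and we take $(1,0,0,0)$. For $g=d_k$ we have $\rho_j=k(j+1)/(j+k)$, and we take $(2k-3,3k-4,k-2,0)$. The four values of $\rho$ are then $2k/3$, $3k/4$, $k/2$ and $1$.

\begin{proposition}\label{prop:system}
There are distinct integers $h_v$, $v\in V$, and integers $u_e$ and $D_e\ge2$, $e\in E$, with the following property. For every sufficiently large $w_0$ there are a multiple $W$ of $w_0!$, a residue class $n_0\bmod W$, positive divisors $c_v$ of $W$ and a positive integer $\beta$, so that for all large $n\equiv n_0\pmod W$:

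i) the numbers $m_v:=(n+h_v)/c_v$ are integers coprime to $W$;

ii) the numbers $n_e:=(n+u_e)/D_e$ are integers, and
\begin{equation}\label{eq:system}
g(n_e+a_i)=\beta\,k^{-\lambda_i(e)}\,g\big(m_{v_i(e)}\big),\qquad e\in E,\quad 1\le i\le r .
\end{equation}
\end{proposition}

\begin{proof}
\emph{The shifts.} Let $a=\max|a_i-a_j|$ and $Y=2aT+1$. For $e=(e_1,\dots,e_r)\in E$ put $\psi_e=\sum_je_jY^j$. These numbers are distinct. Let $M$ be an integer larger than $a$, $r$, $2T^r$ and all $\psi_e$. For a positive multiple $Q$ of $M!$, to be chosen below, set
$$
D_e=1+Q\psi_e,\qquad u_e=-Q\sum_{j=1}^ra_je_jY^j .
$$
The number
$$
u_e+a_iD_e=a_i+Q\sum_{j\ne i}(a_i-a_j)e_jY^j
$$
depends only on the line $v=v_i(e)$, and we call it $h_v$. Lines in different directions give numbers that are incongruent modulo $Q$. Distinct parallel lines give distinct numbers by the choice of $Y$. If $n_e=(n+u_e)/D_e$, then
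\begin{equation}\label{eq:dilate}
n+h_{v_i(e)}=D_e(n_e+a_i).
\end{equation}

Every prime factor of $D_e$ exceeds $M$ and does not divide $Q$. Since $D_e-D_{e'}=Q(\psi_e-\psi_{e'})$, the $D_e$ are pairwise coprime.

Now let $Q/M!$ run over the integers in $[1,X]$, with $X\to\infty$. Some $D_e$ fails to be squarefree for at most $T^rX/M+O(\sqrt X)\le X/2+o(X)$ of these choices. By the Hardy--Ramanujan theorem, all but $o(X)$ choices satisfy $|\omega(D_e)-\log\log X|\le(\log\log X)^{2/3}$ for all $e$. So we can choose $Q$ and an integer $w$ such that all $D_e$ are squarefree and
\begin{equation}\label{eq:w}
w\le\omega(D_e)\le w+C'-C,\qquad C':=\lfloor w/(2r)\rfloor .
\end{equation}

\emph{The primes dividing $D_e$.} For each $e$, allot $C'$ pairs of prime factors of $D_e$ to each index $i$, using no prime twice. By \eqref{eq:w}, the integer
$$
\mu_i(e):=\omega(D_e)-w+C-\lambda_i(e)
$$
lies in $[0,C']$. Attach the exponents $(j_1,j_2)$ to $\mu_i(e)$ of the pairs allotted to $i$, and the exponents $(j_3,j_4)$ to the other pairs allotted to $i$.

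We require that $n_e$ be an integer, and that for every $p\mid D_e$ and every $i$ the exponent of $p$ in $n_e+a_i$ be the attached exponent if $p$ is allotted to $i$, and zero otherwise. The $a_i$ are distinct modulo $p$, and $p>r$, so this is achieved by a congruence condition on $n$ modulo a power of $D_e$. As the $D_e$ are pairwise coprime, some large integer $n=n_1$ meets the requirements for all $e$. By \eqref{eq:dilate} and \eqref{eq:rho},
\begin{equation}\label{eq:ratio}
\frac{g(n_e+a_i)}{g(n+h_{v_i(e)})}
=k^{-\omega(D_e)}(k\theta)^{\mu_i(e)}\theta^{C'-\mu_i(e)}
=k^{C-w}\theta^{C'}k^{-\lambda_i(e)} .
\end{equation}

\emph{The remaining small primes.} Let $w_0$ exceed all $D_e$ and all $|h_v-h_{v'}|$. Let $c_v'$ be the largest divisor of $n_1+h_v$ composed of primes $\le w_0$. Since $g(p^j)$ does not depend on $p$, there are pairwise coprime integers $c''_v$, composed of primes $>w_0$, with $g(c_v'')=\prod_{v'\ne v}g(c'_{v'})$. Put $c_v=c_v'c_v''$. Then $g(c_v)$ is the same for all $v$. Take
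$$
W'=w_0!\prod_vc_v',\qquad W=W'\prod_v(c_v'')^2,
$$
and define $n_0$ by
$$
n_0\equiv n_1\pmod{W'},\qquad n_0+h_v\equiv c_v''\pmod{(c_v'')^2}\quad (v\in V).
$$

Let $n\equiv n_0\pmod W$. A prime $p\le w_0$ divides $n+h_v$ and $n_1+h_v$ to the same power. So the $n_e$ are integers and \eqref{eq:ratio} still holds. A prime factor of $c''_v$ divides $n+h_v$ and $c''_v$ to the same power, and divides no other $n+h_{v'}$. This gives (i). Now \eqref{eq:ratio} gives (ii), with $\beta=k^{C-w}\theta^{C'}g(c_v)$. Finally, for $v=v_i(e)$ we have $n_e+a_i=(c_v/D_e)m_v$, and so
\begin{equation}\label{eq:beta}
\beta=k^{\lambda_i(e)}g(c_v/D_e)
\end{equation}
is a positive integer.
\end{proof}

We fix $w_0>\max|h_v-h_{v'}|$ large enough for Proposition~\ref{prop:system}, and so large that $w_0>N$ and
\begin{equation}\label{eq:dimension}
\prod_{\substack{y\le p<y'\\ p>w_0}}\Big(1-\frac Np\Big)^{-1}\le2\Big(\frac{\log y'}{\log y}\Big)^N,\qquad 2\le y<y' .
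\end{equation}
This is possible by Mertens' theorem.

\section{Sieving the system}\label{sec:sieve}

\subsection{Background on the sieve}
We need the fundamental lemma with its dependence on the dimension \cite[Lemma 6.8 and Theorem 6.9]{FI}. Consider a finite sequence of integers. Suppose that for squarefree $m$, the number of its terms divisible by $m$ is $X\gamma(m)+\varepsilon_m$, where $\gamma$ is multiplicative and $0\le\gamma(p)<1$. Suppose also that
$$
\prod_{y\le p<y'}(1-\gamma(p))^{-1}\le2\Big(\frac{\log y'}{\log y}\Big)^N,\qquad 2\le y<y' .
$$
Then for $u\ge9N+1$, the number of terms with no prime factor $<y$ is
\begin{equation}\label{eq:FL}
\big(1+\vartheta\,2^{10}e^{9N-u}\big)X\prod_{p<y}(1-\gamma(p))+O\Big(\sum_{m<y^u}\mu^2(m)|\varepsilon_m|\Big),\qquad|\vartheta|\le1 .
\end{equation}
We take $u=9N+10$, so that $2^{10}e^{9N-u}<1/10$, and $y=x^\eta$ with $\eta=1/(4u)$.

\subsection{Many solutions with auxiliary conditions}
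Let $\ell_1,\dots,\ell_r$ be as in Theorem~\ref{thm:local}. Put $y_3=x^{1/z^4}$ and
$$
\Lambda':=\sum_{y_2<p\le y_3}\frac1p=z^3-4\log z+o(1).
$$
Set
\begin{equation}\label{eq:K}
J:=\lfloor\Lambda'\rfloor,\qquad K:=\Big\lceil\frac{4N^2\log L}{\log z}\Big\rceil,\qquad \kappa_v:=\ell_i-K-J,
\end{equation}
where $i$ is the direction of the line $v$. Since $z=L^{o(1)}$, we have $\kappa_v=\Lambda+O(\sqrt L)$. So by Stirling's formula
\begin{equation}\label{eq:pi}
\pi_{\kappa_v}\asymp L^{-1/2}.
\end{equation}
Let $\cN$ be the set of $n\equiv n_0\pmod W$ for which all the $n+h_v$, $v\in V$, have type $K$.

\begin{proposition}\label{prop:sieve}
There is a constant $B_0$, depending only on $g$ and $\vec a$, such that for large $x$ the following holds. For some $e\in E$, at least
$$
xz^{-B_0}\prod_{v\in V}\pi_{\kappa_v}
$$
integers $n\in\cN\cap(x/2,x]$ satisfy
$$
g(n_e+a_i)=\beta k^{\ell_i}\quad(1\le i\le r),\qquad \omega^*(n+h_v)=\kappa_v\quad(v\in V).
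$$
\end{proposition}

\begin{proof}
Let $\vec q=(q_v)_{v\in V}$ run over tuples of pairwise coprime squarefree integers in which $q_v$ is the product of $K$ primes from $\cP$, of $\kappa_v$ primes from $\cR$, and of $J$ primes from $(y_2,y_3]$. Put $q=\prod_vq_v$. Then $q$ is coprime to $W$, and
$$
q\le z^{NK}y_2^{2NL}y_3^{NJ}=x^{o(1)} .
$$

Fix $\vec q$. Consider the $n\in(x/2,x]$ with $n\equiv n_0\pmod W$ and $q_v\mid n+h_v$ for all $v$. They form a progression modulo $Wq$, on which the numbers $R_v:=m_v/q_v$ are integer linear forms. We sift the products $\prod_vR_v$. Here $X=x/(2Wq)$ and $|\varepsilon_m|\le N^{\omega(m)}$, with
$$
\gamma(p)=\begin{cases}0,&p\mid W,\\ 1/p,&p\mid q,\\ N/p,&\text{otherwise.}\end{cases}
$$
The hypothesis of \eqref{eq:FL} holds by \eqref{eq:dimension}, and the remainder term is $O(x^{1/3})$. Put
$$
X_{\vec q}:=\frac{x}{2Wq}\prod_{p<x^\eta}(1-\gamma(p))\gg\frac{x}{q(\log x)^N}\;.
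$$
Let $\mathcal S_{\vec q}$ be the set of $n$ in the progression for which no $R_v$ has a prime factor $<x^\eta$. By \eqref{eq:FL}, $|\mathcal S_{\vec q}|\ge X_{\vec q}/2$.

Next fix $v$ and a prime $p\in[x^\eta,x^{1/4}]$. Applying \eqref{eq:FL} to the subprogression on which $p\mid R_v$, we see that $p\mid R_v$ for at most $2X_{\vec q}/p$ elements of $\mathcal S_{\vec q}$. Also $R_v$ has at most four prime factors $>x^{1/4}$. Hence for large $x$, the mean of $\omega(R_v)$ over $\mathcal S_{\vec q}$ is at most
$$
4\sum_{x^\eta\le p\le x^{1/4}}\frac1p+4\le4\log(9N+10)+5\le\frac C{4r}\;.
$$
So $\omega(R_v)>C$ for a proportion at most $1/(4r)$ of $\mathcal S_{\vec q}$. On average over $n$, therefore, at most a quarter of the points of $E$ lie on a line with $\omega(R_v)>C$. It follows that the function $v\mapsto\omega(R_v)$ is small for at least half of the $n\in\mathcal S_{\vec q}$.

The sets $\mathcal S_{\vec q}$ are disjoint, because $q_v$ is the part of $m_v$ composed of primes $<x^\eta$. To sum over $\vec q$ we use the following observation. Suppose that a set of primes, all exceeding $y$, has reciprocal sum $\sigma\ge j/y$. Then the sum of $1/(p_1\cdots p_j)$ over ordered $j$-tuples of distinct primes from the set is at least $(\sigma-j/y)^j$. Applying this to our three sets of primes, and using $\sum_{p\in\cP}1/p\asymp1/\log z$, we get
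$$
\sum_{\vec q}\frac1q\gg(K\log z)^{-2NK}\cdot\prod_{v\in V}\frac{\Lambda^{\kappa_v}}{\kappa_v!}\cdot\Big(\frac{(\Lambda')^{J}}{J!}\Big)^N .
$$
By the choice of $z$ and $K$ we have
$$
K\log(K\log z)\ll\frac{\log L\cdot\log\log L}{\log z}=\log z .
$$
Moreover $(\Lambda')^J/J!\gg e^{\Lambda'}z^{-3/2}$ and $e^{\Lambda+\Lambda'}\sim z^{-7}\log x$. Therefore
$$
\sum_{\vec q}\frac14X_{\vec q}\ \ge\ xz^{-O(1)}\prod_{v\in V}\pi_{\kappa_v}\;.
$$
This is a lower bound for the number of $n\in\bigcup\mathcal S_{\vec q}$ for which $v\mapsto\omega(R_v)$ is small. We discard those $n$ for which some $n+h_v$ is divisible by the square of a prime $\ge x^\eta$. There are $O(x^{1-\eta})$ of them, which is negligible by \eqref{eq:pi}.

Each remaining $n$ lies in $\cN$ and has $\omega^*(n+h_v)=\kappa_v$ for all $v$. For a line $v$ in direction $i$, the number $m_v=q_vR_v$ is squarefree, with $\ell_i+\omega(R_v)$ prime factors. By Lemma~\ref{lem:labels} there is a point $e$ with $\omega(R_{v_i(e)})=\lambda_i(e)$ for all $i$. Then \eqref{eq:system} gives $g(n_e+a_i)=\beta k^{\ell_i}$ for all $i$. One of the $T^r$ points $e$ serves for a proportion at least $T^{-r}$ of these $n$.
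\end{proof}

\section{Removing the auxiliary conditions}\label{sec:indep}

In this section we prove Theorem~\ref{thm:indep}, and the notation is that of its statement. Let $t=|\cP|$, and set
$$
\cB:=\Big\{\prod_{p\in\cP}p^{\nu_p}:\ 0\le\nu_p<t\Big\},\qquad H:=WP^{t+1}.
$$
Then $|\cB|=t^t\le H$, and $WP^2$ divides $H/b$ for every $b\in\cB$. Since $t\asymp z/\log z$, for large $x$ we have
\begin{equation}\label{eq:H}
z\le H\le e^{z^2}.
\end{equation}

\subsection{Independence in a window}
The first lemma is a version of the Kubilius model for $4H+1$ consecutive integers.

\begin{lemma}\label{lem:Poisson}
Let $j$ be uniformly distributed on an interval of at least $\sqrt x$ integers. Then the joint law of the variables $\omega^*(jH+u)$, $|u|\le2H$, is within $O(e^{-z})$ in total variation of the law of independent Poisson variables of mean $\Lambda$.
\end{lemma}

\begin{proof}
Put $U=4H+1$. Every $p\in\cR$ exceeds $U$, so the conditions $p\mid jH+u$ define $U$ distinct residue classes of $j$ modulo $p$. By a \emph{pattern} we mean a set $S\subset\cR$ together with a choice of $u_p\in[-2H,2H]$ for each $p\in S$. The pattern of $j$ records which primes of $\cR$ divide which of the numbers $jH+u$. We compare its law with its law in the model where $j$ is uniform modulo $\prod_{p\in\cR}p$.

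Let $\tau=\lceil10UL\rceil$, and fix a pattern with $|S|\le\tau$. By Bonferroni's inequalities, in either probability space the probability of this pattern differs from $\sum_{0\le i<\tau}(-1)^i\sigma_i$ by at most $\sigma_\tau$. Here $\sigma_i$ is the sum, over all extensions of the pattern by $i$ further primes, of the probability that all the divisibility conditions of the extension hold.

Each such probability is that of one residue class, so its values in the two spaces differ by at most $x^{-1/2}$. The total number of terms, over all patterns with $|S|\le\tau$, is at most $(1+Uy_2)^{2\tau}$. This is $x^{o(1)}$, because $\tau=o(y_1)$ by \eqref{eq:H}. In the model, the sum of $\sigma_\tau$ over all patterns is at most
$$
e^{U\Lambda}\frac{(U\Lambda)^\tau}{\tau!}\le e^{UL}\Big(\frac e{10}\Big)^\tau\le e^{-UL}.
$$
The same bound holds for the probability in the model that $|S|>\tau$. So the two laws of the pattern are within $O(e^{-UL}+x^{-1/3})$ in total variation.

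In the model different primes are independent. For each $p$, the vector $(\one_{p\mid jH+u})_u$ is within $(U/p)^2$ in total variation of a vector of independent Poisson variables of mean $1/p$. Summing over $p\in\cR$ gives a further error $O(U^2/y_1)$. By \eqref{eq:H}, all these errors are $O(e^{-z})$.
\end{proof}

\subsection{Random sums on a hypergraph}
For a finite set $\cE$ of tuples $\vec u=(u_0,\dots,u_s)\in\Z^{s+1}$, let
$$
\mathcal V(\cE):=\{(i,u_i):\ \vec u\in\cE,\ 1\le i\le s\}.
$$
The next lemma combines random sampling with a union bound, in the spirit of Katz and Trevisan \cite{KT}.

\begin{lemma}\label{lem:hyper}
Suppose that distinct members of $\cE$ agree in at most one coordinate, and that at most $\Delta$ members share any given value of $u_0$, where $\Delta\ge1$. Let $\xi_u$, $u\in\Z$, be independent real random variables with mean zero and $|\xi_u|\le1$. Then
$$
\E\max_{F_1,\dots,F_s}\Big|\sum_{\vec u\in\cE}\xi_{u_0}\prod_{i=1}^sF_i(u_i)\Big|
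\le3\sqrt{\Delta^{1-1/s}\,|\mathcal V(\cE)|\,|\cE|},
$$
where the maximum is over all functions $F_i:\Z\to\{0,1\}$.
\end{lemma}

\begin{proof}
Put $\sigma=\Delta^{-1/s}$. Form a random set $\mathcal V'$, independent of the $\xi_u$, by keeping each element of $\mathcal V(\cE)$ independently with probability $\sigma$. Let $\cE'$ consist of the $\vec u\in\cE$ with $(i,u_i)\in\mathcal V'$ for all $i\ge1$. Each $\vec u$ lies in $\cE'$ with probability $\sigma^s$. So for fixed $\xi$ and $F_i$, the sum over $\cE$ is $\sigma^{-s}$ times the expected sum over $\cE'$. Hence the left side of the lemma is at most
\begin{equation}\label{eq:sample}
\sigma^{-s}\,\E_{\mathcal V'}\,\E_\xi\max_{F_1,\dots,F_s}\Big|\sum_{\vec u\in\cE'}\xi_{u_0}\prod_{i=1}^sF_i(u_i)\Big| .
\end{equation}

Fix $\mathcal V'$, which we may take to be nonempty. Let $\delta(u)$ be the number of members of $\cE'$ with $u_0=u$, and put $Z=\sum_u\delta(u)^2$. The maximum in \eqref{eq:sample} is over at most $2^{|\mathcal V'|}$ sums of the form $\sum_uc(u)\xi_u$, with $0\le c(u)\le\delta(u)$. By Hoeffding's lemma, each of them is subgaussian with variance parameter $Z$. So the expectation over $\xi$ is at most
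$$
\sqrt{2Z\log\big(2^{|\mathcal V'|+1}\big)}\le2\sqrt{Z|\mathcal V'|}\;.
$$

Two distinct members of $\cE$ with the same $u_0$ differ in all other coordinates. They both lie in $\cE'$ with probability $\sigma^{2s}$. Thus
$$
\E Z\le\sigma^s|\cE|+\sigma^{2s}\Delta|\cE|=2\sigma^s|\cE|,\qquad\E|\mathcal V'|=\sigma|\mathcal V(\cE)| .
$$
By Cauchy--Schwarz, \eqref{eq:sample} is at most $\sqrt{8\sigma^{1-s}|\mathcal V(\cE)||\cE|}$, and $\sigma^{1-s}=\Delta^{1-1/s}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:indep}}
Let $\Sigma$ be the sum to be estimated, and put $f_0(m)=\one_{\omega^*(m)=\kappa}-\pi_\kappa$. This function is also $\cP$-invariant. So for every $b\in\cB$,
$$
\Sigma=\sum_{\substack{x/2<n\le x\\ n\in\cN}}\ \prod_{i=0}^sf_i\big(b(n+h_i)\big).
$$
Write $n=jH/b+m$ with $1\le m\le H/b$. Then $n\in\cN$ if and only if $m\in\cN$, and
$$
b(n+h_i)=jH+b(m+h_i).
$$
At a cost of $O(H)$, we may replace the condition $x/2<n\le x$ by
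\begin{equation}\label{eq:active}
\frac{bx}{2H}<j\le\frac{bx}H\;.
\end{equation}
For each $j$, let $\cE_j$ be the set of tuples
$$
\vec u=\big(b(m+h_0),\dots,b(m+h_s)\big),
$$
where $b\in\cB$ satisfies \eqref{eq:active} and $m\in\cN\cap[1,H/b]$. All coordinates lie in $[-2H,2H]$. Since the $h_i$ are distinct, any two coordinates of $\vec u$ determine $b$ and $m$. Averaging over $b\in\cB$ gives
\begin{equation}\label{eq:windows}
\Sigma=\frac1{|\cB|}\sum_j\Sigma_j+O(H),\qquad\Sigma_j:=\sum_{\vec u\in\cE_j}\prod_{i=0}^sf_i(jH+u_i).
\end{equation}

We need three counts. First, each $b$ contributes $O(x)$ terms, so
\begin{equation}\label{eq:edges}
\sum_j|\cE_j|\ll|\cB|\,x .
\end{equation}

Second, $m+h_0$ has type $K$. So the part of $u_0$ composed of primes of $\cP$ is $b$ times a product of $K$ primes of $\cP$. Given $u_0$, there are therefore at most $t^K$ choices for $b$. Thus $\cE_j$ satisfies the hypotheses of Lemma~\ref{lem:hyper} with $\Delta=z^K$.

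Third, let $(i,u)\in\mathcal V(\cE_j)$. Then $jH+u=b(n+h_i)$, where $n+h_i$ has type $K$ and lies in $[1,2x]$. Moving its $K$ prime factors from $\cP$ into $b$, we can write
$$
jH+u=b'm',\qquad b'\mid P^t,\qquad1\le m'\le2x(2/z)^K .
$$
The number of choices for $b'$ is $(t+1)^t\le3|\cB|$. Each integer has at most five representations as $jH+u$ with $|u|\le2H$. Hence
\begin{equation}\label{eq:vertices}
\sum_j|\mathcal V(\cE_j)|\ll|\cB|\,x\,(2/z)^K .
\end{equation}

The set $\cE_j$ depends on $j$ only through the conditions \eqref{eq:active}. So the range of $j$ splits into at most $2|\cB|$ intervals on each of which $\cE_j$ is constant. Since $|\cE_j|\le|\cB|H$, the intervals with fewer than $\sqrt x$ integers contribute $O(H^2\sqrt x)$ to $\Sigma$.

On each of the other intervals we use the bound
$$
|\Sigma_j|\le\max_{F_1,\dots,F_s}\Big|\sum_{\vec u\in\cE_j}f_0(jH+u_0)\prod_{i=1}^sF_i(u_i)\Big| .
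$$
As $j$ varies in the interval, the right side is a fixed function of the vector $(\omega^*(jH+u))_{|u|\le2H}$, and is bounded by $|\cE_j|$. By Lemma~\ref{lem:Poisson}, in taking its average we may replace the $f_0(jH+u)$ by independent variables of mean zero and modulus at most $1$, with an error $O(e^{-z}|\cE_j|)$. Then Lemma~\ref{lem:hyper} applies, and \eqref{eq:windows} gives
$$
\Sigma\ll\frac1{|\cB|}\sum_j\Big(\sqrt{z^{K(1-1/s)}\,|\mathcal V(\cE_j)|\,|\cE_j|}+e^{-z}|\cE_j|\Big)+H^2\sqrt x .
$$
By Cauchy--Schwarz, \eqref{eq:edges}, \eqref{eq:vertices} and \eqref{eq:H},
$$
\Sigma\ll x\sqrt{z^{K(1-1/s)}(2/z)^K}+xe^{-z}=x\big(2z^{-1/s}\big)^{K/2}+xe^{-z},
$$
which proves Theorem~\ref{thm:indep}. \qed

\section{The frequency of coincidences}

\subsection{Proof of the lower bounds in Theorems~\ref{thm:main} and \ref{thm:local}}
We return to the notation of \S\ref{sec:sieve}, and let $e$ be the point given by Proposition~\ref{prop:sieve}. Write $m^\flat$ for the largest divisor of $m$ coprime to $P$. For each of the $r$ lines $v=v_i(e)$ through $e$, let $f_v$ be the indicator function of the set of $m$ with
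$$
g(m^\flat)=g(c_v)\,k^{\ell_i+\lambda_i(e)-K}.
$$
This function is $\cP$-invariant. For large $n\in\cN$ we have
$$
k^Kg\big((n+h_v)^\flat\big)=g(n+h_v)=g(c_v)g(m_v).
$$
So by \eqref{eq:system}, $f_v(n+h_v)=1$ if and only if $g(n_e+a_i)=\beta k^{\ell_i}$. Proposition~\ref{prop:sieve} therefore gives
\begin{equation}\label{eq:before}
\sum_{\substack{x/2<n\le x\\ n\in\cN}}\ \prod_{v\ni e}f_v(n+h_v)\prod_{v\not\ni e}\one_{\omega^*(n+h_v)=\kappa_v}\ \ge\ xz^{-B_0}\prod_{v\in V}\pi_{\kappa_v}\;.
\end{equation}

We now replace the factors $\one_{\omega^*(n+h_v)=\kappa_v}$ by the constants $\pi_{\kappa_v}$, one at a time. At each stage we use Theorem~\ref{thm:indep} with $s=N-1$ and $h_0=h_v$. The function at each other shift is one of the $f_{v'}$, one of the remaining indicators, or the constant $1$. All of these are $\cP$-invariant with values in $\{0,1\}$. For large $x$, \eqref{eq:K} gives
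$$
\big(2z^{-1/(N-1)}\big)^{K/2}\le z^{-K/(2N)}\le L^{-2N},
$$
and also $e^{-z}\le L^{-2N}$. So the left side of \eqref{eq:before} equals
$$
\#\Big\{n\in\cN\cap(x/2,x]:\ g(n_e+a_i)=\beta k^{\ell_i}\text{ for all }i\Big\}\cdot\prod_{v\not\ni e}\pi_{\kappa_v}+O(xL^{-2N}).
$$

By \eqref{eq:pi}, the right side of \eqref{eq:before} is $xL^{-N/2+o(1)}$, so the error term is negligible. The factors $\pi_{\kappa_v}$ with $v\not\ni e$ cancel. The map $n\mapsto n_e$ is injective, and $1\le n_e\le x$. Hence
$$
\#\Big\{n\le x:\ g(n+a_i)=\beta k^{\ell_i}\text{ for all }i\Big\}\ge\frac12\,xz^{-B_0}\prod_{v\ni e}\pi_{\kappa_v}\gg\frac{x}{L^{r/2}}\,z^{-B_0}.
$$
This is the lower bound in Theorem~\ref{thm:local}, with $B=B_0+1$. If $g=2^\omega$, then $\beta$ is a power of $2$ by \eqref{eq:beta}, and we remove it by shifting all the $\ell_i$ by a constant.

Finally take $\ell_1=\dots=\ell_r=\ell$, and sum over the integers $\ell$ with $|\ell-L|\le\sqrt L$. There are at least $\sqrt L$ of them, and they give disjoint sets of $n$. This proves the lower bound in Theorem~\ref{thm:main}. \qed

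\subsection{Proof of the upper bounds}
We use the theorem of Nair and Tenenbaum \cite{NT}, in the form given by Henriot \cite[Theorem 5]{Henriot}, which allows fixed prime divisors. For the polynomials $n+a_i$ it gives the following. Suppose that $F:\N^r\to[0,\infty)$ satisfies
$$
F(m_1n_1,\dots,m_rn_r)\le\min\big(A_1^{\Omega(m)},A_2m^\epsilon\big)F(n_1,\dots,n_r)
$$
whenever $m=m_1\cdots m_r$ is coprime to $n_1\cdots n_r$, where $\epsilon>0$ is small enough in terms of $r$. Then for large $X$,
\begin{equation}\label{eq:NT}
\sum_{X<n\le2X}F(n+a_1,\dots,n+a_r)\ll\frac X{(\log X)^r}\sum_{n_1\cdots n_r\le X}\frac{F(n_1,\dots,n_r)}{n_1\cdots n_r},
\end{equation}
with a constant depending only on $\vec a$, $A_1$ and $A_2$. Here we have used that the integers $n$ with $n_i\mid n+a_i$ for all $i$ have density $O(1/(n_1\cdots n_r))$.

Let $G=\log g/\log k$, an additive function with $G(p)=1$. We apply \eqref{eq:NT} to
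$$
F_1=\prod_{i=2}^rk^{-|G(n_i)-G(n_1)|}\qquad\text{and}\qquad F_2=\prod_{i=1}^rk^{-|G(n_i)-b_i|},
$$
where $k^{b_i}=\beta k^{\ell_i}$. Multiplying the $n_i$ by $m_i$ as above increases these functions by a factor at most $\prod_ig(m_i)^r$, so the hypothesis holds uniformly in the $b_i$. The function $F_1$ equals $1$ on the tuples counted in Theorem~\ref{thm:main}, and $F_2$ equals $1$ on those counted in Theorem~\ref{thm:local}.

Let $Z$ be a random integer composed of primes $\le X$, which takes the value $n$ with probability $n^{-1}\prod_{p\le X}(1-1/p)$. Let $Z_1,\dots,Z_r$ be independent copies of $Z$. By Mertens' theorem, the right side of \eqref{eq:NT} is $\ll X\,\E F(Z_1,\dots,Z_r)$.

Now $G(Z)$ is a sum of independent variables, one for each prime $p\le X$. The variable for $p$ takes each of the values $0$ and $1$ with probability at least $1/(2p)$. By the Kolmogorov--Rogozin inequality \cite{Rogozin}, $G(Z)$ lies in any given interval of length $1/2$ with probability $O((\log\log X)^{-1/2})$. Hence
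$$
\E\,k^{-|G(Z)-b|}\ll(\log\log X)^{-1/2}
$$
uniformly in real $b$. It follows that
$$
\E F_1\ll(\log\log X)^{-(r-1)/2},\qquad \E F_2\ll(\log\log X)^{-r/2}.
$$
Summing over dyadic ranges with $X\ge\sqrt x$, and counting smaller $n$ trivially, gives the upper bounds in Theorems~\ref{thm:main} and \ref{thm:local}. \qed

\subsection{Discussion}\label{sec:discussion}
The factor $z^{-B}$ has two sources. We ask that each $n+h_v$ have type $K$, which costs $(K\log z)^{-O(K)}$. We also restrict the other prime factors of $n+h_v$ outside $\cR$, to which Lemma~\ref{lem:Poisson} does not apply, and this costs $z^{-O(1)}$. Our use of Theorem~\ref{thm:indep} requires $z^K$ to be a large power of $L$, and the choice of $z$ balances the two losses. To reach the exact order of magnitude in \eqref{eq:conj} one would have to remove both.

The function $\Omega$ is excluded because $2^\Omega$ is completely multiplicative. All the ratios $\rho_j$ are then equal to $1$, and \eqref{eq:rho} has no solution. Division by $D_e$ changes the $r$ values by the same amount, so the labels of Lemma~\ref{lem:labels} cannot be realized in this way. The upper bound in Theorem~\ref{thm:main} also holds for $\Omega$, by the same proof with $G=\Omega$ and with $k$ replaced by a number slightly larger than $1$ in the definition of $F_1$.

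\end{document}
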